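\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde O}
\newcommand{\tr}[1]{\langle #1\rangle}
\newcommand{\up}{\mathrm{up}}
\newcommand{\bc}{\bar c}

\begin{document}
\title{Maximum Weight $f$-Matching Below the $n^{2/3}m$ Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for maximum weight $f$-matching in simple
graphs with integer weights. Its expected time is $\tO(K(n+K))$, where
$K=(m\,f(V))^{1/3}$. Up to logarithmic factors this never exceeds the bound
$n^{2/3}m$, proved by Gabow for the unweighted problem and by Duan, He and
Zhang for the weighted one. It is polynomially smaller unless $m$ is close
to $n$ or $f(V)$ is close to $n^2$.

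When $f(V)=O(n)$, and in particular for ordinary weighted matching, the time
is $\tO(n^{4/3}m^{1/3})$. This improves the $\tO(\sqrt n\,m)$ bound of Gabow
and Tarjan for $m\ge n^{5/4+\epsilon}$.
\end{abstract}

\section{Introduction}

The classical fast matching algorithms work in phases, and each phase reads
the whole graph. Their time is $m$ times the number of phases. This approach
is due to Hopcroft and Karp \cite{HK}, Karzanov \cite{K} and Even and Tarjan
\cite{ET} for bipartite graphs, and to Micali and Vazirani \cite{MV} for
ordinary matching in general graphs. Gabow \cite{G23} carried it over to
$f$-matching. He finds a maximum cardinality $f$-matching of a simple graph
in time
\begin{equation}\label{old}
O\big(\min\{n^{2/3},\sqrt{f(V)}\}\;m\big).
\end{equation}

The unweighted problem has since been settled up to subpolynomial factors.
Li, Li and Zhang \cite{LLZ} achieve randomized time $n^{2+o(1)}$. A preprint
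of OpenAI \cite{O} achieves randomized time $m^{1+o(1)}$, for matchings and
for $f$-factors. So a polynomial improvement that is still of interest must
concern a more general problem. The obvious one has edge weights.

Weighted bipartite problems are solved by minimum cost flow, in time
$\tO(m+n^{3/2})$ \cite{B21} or $m^{1+o(1)}$ \cite{CKL}. For general graphs
the best bounds we know of are still \eqref{old}, with extra logarithmic
factors. They are due to Gabow and Tarjan \cite{GT} and Duan, Pettie and Su
\cite{DPS} for $f\equiv1$, and to Duan, He and Zhang \cite{DHZ} and Gabow
\cite{G23b} for arbitrary $f$. (Algebraic algorithms such as \cite{GS} depend
linearly on the largest weight.)

This paper finds a maximum weight $f$-matching of a simple graph in expected
time
\begin{equation}\label{new}
\tO\big(n\,(m f(V))^{1/3}+(m f(V))^{2/3}\big).
\end{equation}
We may assume $n\le f(V)\le 2m$. So \eqref{new} is always $\tO(n^{2/3}m)$,
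and it is $\tO(\sqrt{f(V)}\,m)$ for $m\ge n^{5/4}$. For example, weighted
matching with $m=n^{3/2}$ takes time $\tO(n^{11/6})$ instead of $\tO(n^2)$.
The result falls short of the almost-linear bound that one would like, and
for unit weights it does not supersede \cite{O}.

Our approach is to run weighted searches that inspect only a small part of
the graph. Three difficulties arise.

\begin{itemize}
\item A search that skips edges returns infeasible duals. We skip edges by
lengthening them at random. The lengths are adjusted so that each edge is
nearly feasible on average over a sequence of searches.

\item Skipped edges must be monitored. In a bipartite graph the monitoring
is paid for by edges that gain slack. Near a blossom no edge need gain slack.
We show this happens only near large blossoms, and these are few.

\item The searches are accurate only to a constant factor. We recover an
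exact optimum by perturbing the costs and then halving the perturbation
repeatedly.
\end{itemize}

Several ideas come from earlier work. Sampling edges with adaptive weights is
due to Li \cite{L} for maximum flow. Li, Li and Zhang \cite{LLZ} adjust such
weights stochastically for unweighted matching, and treat large blossoms
separately. Duan, Pettie and Su \cite{DPS} had already exploited the scarcity
of large blossoms. Our first stage, and our use of heavy paths to remove old
blossoms, adapt Gabow and Tarjan \cite{GT}. Trails are spread out by the
usual multiplicative updates \cite{GKo}.

\paragraph{Content and structure of the paper}
Section \ref{BackSec} sets up blossoms and the weighted search, and outlines
the bound. Section \ref{RoundSec} proves the main lemma, on searches that
inspect few edges. Section \ref{AlgSec} gives the algorithm and proves
\eqref{new} as Theorem \ref{MainThm}.

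\paragraph*{Terminology and conventions}
The given graph $G=(V,E)$ is simple. It has $n$ vertices, $m$ edges and
integer weights of magnitude at most $W$. An {\em $f$-matching} is a set of
edges with at most $f(v)$ edges at each vertex $v$. We assume
$1\le f(v)\le\deg(v)$ and write $\Phi=f(V)$.

A function applied to a set denotes the sum over that set, and
$a^+=\max\{a,0\}$, $a^-=\max\{-a,0\}$. A {\em trail} may repeat nodes but not
edges. $\tO$ hides powers of $\log(nW)$. In a subproblem $n,m,\Phi$ denote
its own parameters, but logarithms and ``high probability'' always refer to
the given graph.

\section{Background}\label{BackSec}

\subsection{Networks and Blossoms}

We use the blossoms of \cite{G18}, in a notation that treats matched and
unmatched edges alike.

In a {\em network} each edge has two ends, or just one (a {\em half-edge}).
Each end lies at a node and has a sign $\pm1$. Edges have costs $c$ and nodes
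have demands. A {\em solution} gives each edge a value $x(e)\in\{0,1\}$ so
that the signed sum at each node equals its demand. We seek a solution of
minimum cost. To model $G$, make all signs $+1$, take demands $f$, negate the
weights, and add $f(v)$ half-edges of cost 0 at each $v$.

The word {\em vertex} is reserved for nodes of $V$. We sometimes cut an edge
into parts using {\em joints}. A joint has demand 0, and its two ends have
opposite signs. We represent an unmet demand by a {\em stub}. This is an
artificial edge of value 1 that joins the node to a private {\em leaf}.
Leaves have no constraint. Thus the current vector $x$ meets every demand,
and a solution must also give each stub the value 0. The number of stubs is
$\Delta$.

Flipping $x(e)$ changes the cost by $\bc(e)=\pm c(e)$. At each end of $e$ it
changes the signed sum by $\pm1$, the {\em type} of that end. An end at a
leaf has type $+1$. A set of edges is {\em balanced} if the types of its ends
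sum to 0 at every node other than a leaf. A trail {\em alternates} if it
passes through nodes using ends of opposite types. An {\em augmenting trail}
is an alternating trail that starts at a leaf and finishes at another leaf or
with a half-edge.

Blossoms are defined recursively. Suppose some disjoint blossoms have been
contracted, and call the other nodes {\em atoms}. A blossom $B$ has one
{\em base edge} $\eta(B)$. Its other edges with exactly one end in $B$ are
its {\em petals}. Every node has two {\em sides}. For an atom they are the
ends of the two types. For a blossom they are the base edge and the petals.
Take a cycle, a node $\alpha$ of the cycle, and an edge $\eta$ leaving the
cycle at $\alpha$. Suppose both cycle ends at $\alpha$ are on the side
opposite $\eta$, and at every other node the two cycle ends are on opposite
sides. Then the nodes of the cycle form a blossom with base edge $\eta$.

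Two standard facts follow by induction.
\begin{itemize}
\item[(B1)] An edge that leaves two nested blossoms is the base edge of both
or of neither.
\item[(B2)] For any $v\in B$ and either type, there is an alternating trail
that starts with $\eta(B)$, continues on cycle edges, and ends at $v$ with
that type. It crosses each subblossom containing $v$ only on its base edge.
It crosses any other subblossom on its base edge and one petal, or not at
all.
\end{itemize}

Let $\chi_B(e)$ be $1$ for a petal of $B$, $-1$ for $\eta(B)$, and 0
otherwise. A {\em state} consists of $x$, a laminar family of blossoms, and
duals $y$ on nodes and $z\ge0$ on blossoms. Every edge must have nonnegative
{\em slack}
\[
s(e)=\bc(e)-\sum_{\text{ends of }e}\text{type}\cdot y(\text{node})
-\sum_B\chi_B(e)z(B),
\]
and the cycle edges must be {\em tight}, i.e., have slack 0. Other base edges
need not be tight. For a balanced set $Q$, summing gives
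\begin{equation}\label{len}
\bc(Q)=\ell(Q)+y(\text{leaves of }Q),\qquad
\ell(Q)=s(Q)+\sum_B\chi_B(Q)z(B).
\end{equation}
We call $\ell(Q)$ the {\em length} of $Q$. Each $\chi_B(Q)$ is even and at
least $-1$, so it is nonnegative.

The {\em gap} of a state is the least value of $\ell(x\oplus x^*)$ over all
solutions $x^*$. By \eqref{len} it equals the optimum cost minus
$c\cdot x+y(\text{all leaves})$. In particular a state without stubs is
optimal.

We use three operations on states.

\paragraph*{Dissolving}
Remove a maximal blossom $B$ and add $z(B)$ to $\bc(\eta(B))$. No slack
decreases.

\paragraph*{Augmenting}
Contract the maximal blossoms. Take a set of tight edges that has equally
many ends on the two sides of each node other than a leaf. Extend it through
the blossoms by (B2) and flip it. With base edges updated as usual this gives
a state with the same gap. A flipped stub is {\em spent} and is ignored from
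then on.

\paragraph*{Cleaning}
Delete each spent stub, and remove the blossoms that have it as base edge. By
(B1) these include all their ancestors, and the remaining slacks do not
decrease.

Then suppress each joint $w$ that has no stub, merging its two edges and
adding their costs. Their slacks add, except when a blossom $B$ contains both
neighbors of $w$ but not $w$. If both edges are petals of $B$, the merged
edge gains further slack. Should $B$ and $w$ form the cycle of a blossom
$B'$, we identify $B'$ with $B$ and add their $z$-values. If one of the edges
is $\eta(B)$ then $w$ is in no blossom, since a node of degree two cannot
play the role of $\alpha$. In that case remove all blossoms containing both
neighbors. Their terms cancel on the merged edge, and their other petals gain
slack.

Cleaning changes neither the gap nor the cost of an edge of $G$. A
{\em clean} state has $O(n+\Delta)$ nodes, blossoms and cycle edges.

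\subsection{The Weighted Search}

The search of \cite{G18} grows a tree of tight edges from each leaf, with
maximal blossoms contracted. The side of a node containing the edge from its
parent is {\em inner}, and the other side is {\em outer}. The end at a leaf
is outer. A blossom is called inner or outer according to its petals. As time
$t$ increases from 0 the duals change, so that an outer end lowers the slack
of its edge at rate 1 and an inner end raises it at rate 1. Thus $y$ of each
leaf and $z$ of each outer blossom increase at rate 1, and $z$ of each inner
blossom decreases at rate 1.

The search {\em uses} a tight edge with an outer end in three cases. If the
other end is in no tree, its node is added to the tree. If the other end is
outer and in the same tree, the cycle becomes an outer blossom. If the other
end is outer and in another tree, or the edge is a half-edge, the search
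stops with an augmenting trail. This trail has length 0 in the final state.
An inner blossom whose $z$-value reaches 0 is expanded, and the alternating
path through its cycle takes its place in the tree. (If that path is the
whole cycle it forms a new outer blossom.) Ties are broken in a fixed order.

In a clean state the search uses $O(n+\Delta)$ edges, and the trail it finds
has $O(n+\Delta)$ edges.

A {\em port} is a vertex $v$ together with a type. Its {\em height} is
$\text{type}\cdot y(v)+z\{B:v\in B\}$. An edge that is not a base edge and
has ports $u,v$ satisfies
\begin{equation}\label{height}
s(e)=\bc(e)-\text{height}(u)-\text{height}(v)+2z\{B:e\subseteq B\}.
\end{equation}
Heights change at rate $1$, $0$ or $-1$. A port whose height increases is
{\em outer}, and it remains outer for the rest of the search.

The priority queue implementation (as in \cite{GMG,G18}) takes time $\tO(1)$
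per node and edge. It keeps the edges with two outer ends in a heap. Any
other port keeps its edges from outer ends in a heap of its own. The initial
blossoms are intervals of ports, so their minima are range queries. Hence
edges can be supplied during the search, at any time when their slack is
nonnegative. We can also set an {\em alarm} for the moment when
$t+\text{height}(v)$ reaches a given value, since this behaves like an edge
from a leaf to $v$.

\subsection{Outline of the Bound}

The main task is to remove all stubs while changing the costs by a small
fraction of the gap. Phases that read every edge reduce the number of stubs
to any desired $\Delta\le\Phi$ in time $\tO(m\Phi/\Delta)$. The key property
is
\begin{equation}\tag{$*$}
\text{$\Delta$ stubs can be removed in time }
\tO\big(m+N\Delta+n\sqrt{m+N\Delta}\big)+\Phi^{1+o(1)},
\quad N=n+\Delta.
\end{equation}
Let $K=(m\Phi)^{1/3}$ and $\Delta=K^2/(n+K)$. Then $N\Delta\le K^2$, and both
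times are $\tO(K(n+K))$.

\section{Searching with Few Edges}\label{RoundSec}

Fix a clean state, called the {\em original} state. Throughout this section
$s$ and $\ell$ refer to it, and $N=n+\Delta$. A {\em penalty} is a
nonnegative function on edges, and $\|p\|$ denotes its sum. Property $(*)$
rests on the following lemma, whose algorithm we call a {\em round}.

\begin{lemma}\label{RoundLem}
Let $L>0$ and let $T$ be an integer, $1\le T\le\Delta$. In expected time
$\tO(m+NT+n\sqrt{m+NT})$ we can find, with high probability, one of the
following.

(a) At least $T/2$ augmenting trails of length at most $2L$, with each edge
on $O(\log n)$ of them.

(b) A penalty $\bar p\ge L/m$ with $\|\bar p\|=O(LT\log n)$, such that every
augmenting trail $P$ has $2\ell(P)+\bar p(P)\ge L/2$.
\end{lemma}

\paragraph*{Penalties}
We cannot simply add a penalty to the costs, because cycle edges must stay
tight. The next lemma supplies a substitute.

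\begin{lemma}\label{PenLem}
Let $p$ be a positive penalty whose values differ by at most a polynomial
factor. There are a penalty $p'$ with $\|p'\|=O(\|p\|\log n)$ and a state for
the costs $\bc+p'$, obtained by removing blossoms, such that every augmenting
trail $P$ has
\[p(P)\le\ell(P)+p'(P).\]
The right-hand side is the length of $P$ in the new state. Also
$p'(e)\le p(e)$ unless $e$ is a base edge.
\end{lemma}

\begin{proof}
Let $p(B)$ be the total penalty of the edges inside $B$. The {\em class} of
$B$ is $\lceil\log_2p(B)\rceil$. Two disjoint subblossoms of $B$ cannot both
have the class of $B$. So each class consists of disjoint chains. Let $Z(B)$
be the sum of $z$ over $B$ and its ancestors in the same class.

While some maximal blossom has $Z(B)<p(B)$, dissolve it. Then add $p(e)$ to
$\bc(e)$ for each edge not inside a remaining blossom, and add $p(B)$ to
$\bc(\eta(B))$ for each remaining maximal blossom. The blossoms dissolved in
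one class have total $z$-value at most $\|p\|$. There are $O(\log n)$
classes, so $\|p'\|$ is as claimed. The leaves keep their duals, so
\eqref{len} gives the new length of $P$.

Suppose $P$ has an edge inside a remaining maximal blossom $B$. It suffices
to charge $p(B)$ to $\ell(P)+p'(P)$. This is immediate if $\eta(B)\in P$.
Otherwise consider a blossom $A$ counted in $Z(B)$. If $\eta(A)\notin P$ then
$\chi_A(P)\ge2$, so $A$ contributes at least $z(A)$ to $\ell(P)$. If
$\eta(A)\in P$ then $A$ was dissolved, and it contributes $z(A)$ to $p'(P)$.
The total is at least $Z(B)\ge p(B)$. Different blossoms $B$ charge different
chains.
\end{proof}

\paragraph*{The searches of a round}
An edge is {\em ordinary} if it joins two distinct vertices, is not a cycle
edge or a base edge, and has $s(e)\le2L$. Each ordinary edge has a
{\em level} $j\ge0$, initially 0. Let $R_j=2^jL/m$. For an edge of level $j$
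write
\[\tr a=\min\{1,|a|/R_j\}.\]
This function is subadditive.

Start with $p\equiv L/m$ and repeat the following steps $T$ times.
\begin{enumerate}
\item Apply Lemma \ref{PenLem} to $p$ and the original state.
\item For each ordinary edge of level $j\ge1$, add to $\bc(e)$ an independent
{\em delay} $\delta(e)$, uniform in $[0,R_j]$. Other edges have
$\delta(e)=0$.
\item Search until time $L$ or until an augmenting trail is found. In the
second case record the trail and double $p$ on its edges. Do not augment.
\item Update the levels as described next. Then return to the original state.
\end{enumerate}

Let $\tau$ be the time when the search stops. Let $r(e)$ be the final slack
of $e$ minus $\delta(e)$. Let $z^+(B)$ be the time that $B$ spends as a
maximal outer blossom, and let $|B|$ count its vertices. Define
\[
\epsilon(B)=\min\{1,|B|T/n\},\qquad
\xi(e)=\sum_{B:\ e\text{ a petal of }B}\epsilon(B)z^+(B),
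\]
\[
\up(e)=r(e)^++s(e)+p(e)+\xi(e).
\]
Here $p$ has the value it had in Step 1.

An ordinary edge that the search uses receives a {\em debit}. An unused one
receives a {\em credit} with some probability that is at most $\tr{\up(e)}$
and is specified later. Let $\Lambda$ be a large multiple of $\log n$. An
edge moves up one level after $20\Lambda$ credits. An edge of positive level
moves down after $\Lambda$ debits. Either move resets both counts.

Since $\up(e)\le n^{O(1)}L$, we can stop promotions at a level
$J=O(\log n)$ where the expected number of credits in the whole round is
below 1. There are $O(NT)$ debits, hence $\tO(m+NT)$ moves. So
\begin{equation}\label{credits}
\text{the expected number of credits in a round is }\tO(m+NT).
\end{equation}

A subscript $i$ will refer to the $i$th search. The next lemma is the
averaged form of feasibility.

\begin{lemma}\label{AvgLem}
With high probability every edge has
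$\sum_i\big(r_i(e)+s(e)+p_i(e)+\xi_i(e)\big)\ge0$.
\end{lemma}

\begin{proof}
The claim is $\sum_ir_i(e)^-\le\sum_i\up_i(e)$. An edge without a delay has
$r(e)\ge0$, so assume $e$ is ordinary.

Consider a search in which $e$ has level $j\ge1$. Condition on the earlier
searches and the other delays. Run the search without $e$, and let $\nu\ge0$
be the largest amount by which the undelayed slack of $e$ ever falls below 0.
The real search follows this run until it uses $e$. It uses $e$ if
$\delta(e)<\nu$, and only if $\delta(e)\le\nu$. In all cases
$r(e)^-\le\min\{\nu,\delta(e)\}$. So $r(e)^-$ is at most $R_j$ times the
conditional probability of a debit.

Apply the Chernoff bound for adapted trials to the debits of $e$, and
separately to its credits. With high probability, in every interval of
searches the number $S$ of successes and the sum $M$ of conditional
probabilities satisfy $M\le2S+\Lambda$ and $S\le2M+\Lambda$. Therefore a stay
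at level $j\ge1$ has $\sum r_i(e)^-\le3\Lambda R_j$. A stay at level $j$ that
ends in a promotion has $\sum\up_i(e)\ge9\Lambda R_j$.

Let $U_j$ count the promotions of $e$ from level $j$. There are at most
$U_{j-1}+U_j$ stays at level $j\ge1$. Hence
\[
\sum_ir_i(e)^-\le3\Lambda\sum_{j\ge1}(U_{j-1}+U_j)R_j
\le9\Lambda\sum_{j\ge0}U_jR_j\le\sum_i\up_i(e).\qedhere
\]
\end{proof}

\paragraph*{Correctness of a round}
A recorded trail $P$ has $\ell(P)+p'(P)\le2\tau\le2L$ by \eqref{len}. So
$p(P)\le2L$ by Lemma \ref{PenLem}, and $\|p\|\le L+2LT$ at all times. Thus no
penalty is doubled more than $O(\log n)$ times. If at least $T/2$ searches
find a trail we have (a).

Otherwise $\sum_i\tau_i\ge LT/2$. Let $q_i$ be the penalty that puts
$\epsilon(B)z^+(B)$ on $\eta(B)$ for each outer blossom $B$ of search $i$.
The maximal outer blossoms at any time are disjoint, so $\|q_i\|\le LT$.

Take any augmenting trail $P$. Comparing \eqref{len} in the original and
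final states gives
\[
\ell(P)+p'_i(P)\ \ge\ \tau_i+r_i(P)+\sum_B\chi_B(P)\,\epsilon(B)z^+(B)
\ =\ \tau_i+r_i(P)+\xi_i(P)-q_i(P).
\]
Sum over $i$ and apply Lemma \ref{AvgLem} and $s(P)\le\ell(P)$. This yields
\[
\sum_i\tau_i\le\sum_i\big(2\ell(P)+p_i(P)+p'_i(P)+q_i(P)\big).
\]
So (b) holds for the average $\bar p$ of the penalties $p_i+p'_i+q_i$.

\medskip
It remains to implement the round. We maintain, for each blossom, the total
penalty of the edges for which it is the smallest blossom containing both
ends. Step 1 then takes time $\tO(N)$, with individual slacks computed on
demand. Edges that are not ordinary are easily handled. There are $O(N)$
cycle edges, base edges, loops, and edges at joints or leaves. Among the
other half-edges at a port, only one with least $s+p$ matters. The remaining
edges have $s(e)>2L$ and cannot become tight. The problem is to avoid looking
at most ordinary edges.

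\paragraph*{Pieces}
Form the tree of original blossoms, with an added root and with the nodes of
the network at the bottom. Partition it into heavy paths. Let $A$ be the
nearest common ancestor of the ends of an ordinary edge. At least one end
lies in a light child of $A$. Call it the {\em left} end and the other the
{\em right} end. Group the edges by their level and by the heavy path
containing $A$.

Each group is a bipartite graph on left and right copies of ports. We still
call these copies ports. A vertex occurs in $\tO(1)$ groups. Within a group
all edges at a left port $u$ have the same ancestor $A(u)$.

Let $d=\lceil\sqrt{m+NT}/T\rceil$. The {\em volume} of a set of ports is the
sum of their degrees.

\begin{lemma}\label{PieceLem}
For some $\phi=1/\log^{O(1)}n$ we can keep the groups partitioned into
{\em pieces} and a total of $\tO(nd)$ leftover edges, in amortized time
$\tO(1)$ per insertion or deletion. Each vertex occurs in $\tO(1)$ pieces.
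With high probability each piece has minimum degree at least $\phi d$, and
any set of its ports with at most half its volume is left by at least $\phi$
times that set's volume in edges.
\end{lemma}

\begin{proof}
This is the dynamic decomposition of \cite{BBG}, with loops added to control
degrees. We use two theorems of Saranurak and Wang \cite{SW}. First, a graph
with $k$ edges can be split into $\phi$-expanders by removing
$O(\phi k\log^3k)$ edges, in randomized time $\tO(k/\phi)$. Second, under
$i\le\phi k/10$ deletions from a $\phi$-expander with $k$ edges, one can
prune a growing set of volume $O(i/\phi)$ and keep a $\phi/6$-expander, in
time $\tO(i/\phi^2)$.

Keep the edges of a group in $O(\log n)$ buckets, merged as in a binary
counter. To build a bucket, repeat the following while it has more than $d$
edges per nonisolated port. Add $d$ loops at each such port and extract
expanders containing at least half the edges. The edges that finally remain
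are leftover. Handle deletions by pruning, and reinsert the pruned edges.
When an expander exhausts its allowed deletions, reinsert all its edges. The
loops give the degree bound. Finally rename $\phi/6$ as $\phi$.
\end{proof}

Leftover edges and edges of level 0 are supplied at the start of every
search. The edges of the other pieces are {\em revealed} as the search runs.

\paragraph*{Revealing edges}
Fix a search and a piece $X$ of level $j\ge1$. Write $R=R_j$ and let $|X|$ be
the number of its ports. Degrees are taken in $X$.

Let $g(v)$ be the current height of port $v$ minus its original height. For a
left port, add twice the total decrease in $z$ of the original blossoms that
contain $A(v)$. (A blossom dissolved in Step 1 has decreased to 0.) This
extra term is constant once $v$ is outer or $A(v)$ has been removed.

Let $\tau_e$ be the first time the ends of $e=uv$ lie in a common outer
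blossom. As long as $e$ is unused, \eqref{height} shows the dual changes have
lowered its slack by
\begin{equation}\label{kappa}
\kappa(e)=g(u)+g(v)-2(t-\tau_e)^+.
\end{equation}
It suffices to maintain $\kappa(e)<\delta(e)$ for each unrevealed edge. The
search then behaves as if all edges were present.

A maximal outer blossom containing more than half the volume of $X$ is the
{\em giant}. We detect it by merging lists of volumes, smaller into larger,
as outer blossoms form. Let $\tau_v$ be the time when $v$ joins the giant.
Set $\tau_e$ or $\tau_v$ to $\tau$ if the event never occurs.

Initially $\kappa(e)\le0$. It increases only while the ends of $e$ are in
different contracted nodes and one of them is outer. At such a time we can
name the ends so that $u$ is outer and $v$ is not in the giant. Call $u$ a
{\em tail} and $v$ a {\em head}. Then
\[\kappa(e)=\big(t+g(v)\big)-\big(t-g(u)\big).\]
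The quantity $t-g(u)$ is constant from the time $u$ becomes outer, and
$t+g(v)$ never decreases.

We treat the two directions separately, one with tails on the left and one
with tails on the right. Fix a direction. For the analysis define
\[
\psi(u)=\tau-g(u)\ \text{ at time $\tau$, on the tail side},\qquad
\psi(v)=\tau_v+g(v)\ \text{ at time $\tau_v$, on the head side}.
\]

\begin{lemma}\label{RevealLem}
With high probability one direction can be handled in time $\tO(C^*)$, where
\[C^*=|X|+\min_\theta\sum_v\deg(v)\tr{\psi(v)-\theta}.\]
\end{lemma}

\begin{proof}
Maintain a threshold $\theta$ and a radius $\omega(v)$ for each port. Radii
start at $R/\deg(v)$ and are doubled as needed, until they reach $R$. The
radius of an outer port $u$ on the tail side must exceed $\theta-(t-g(u))$.
The radius of a port $v$ on the head side must exceed $t+g(v)-\theta$, until
$v$ joins the giant. The second condition is monitored by alarms. For a left
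port we impose it only when no remaining original blossom contains $A(v)$,
since before that its edges are inside a blossom.

Reveal every edge at $v$ with $\delta(e)\le2\omega(v)$. An unrevealed edge
from a tail $u$ to a head $v$ then has
$\delta(e)>\omega(u)+\omega(v)\ge\kappa(e)$, as required.

Delays are generated lazily. When a radius becomes $\omega$, each unrevealed
edge at that port qualifies with conditional probability at most $2\omega/R$.
We sample candidates at that rate and thin them to the correct probabilities.
With high probability this takes time $\tO(\deg(v)\tr\omega)$.

Let $\Sigma_1$ and $\Sigma_2$ be the sums of $\deg(v)\tr{\omega(v)}$ over the
tail and head sides. At all times
\[
\Sigma_1\le|X|+2\sum_u\deg(u)\tr{(\theta-\psi(u))^+},\qquad
\Sigma_2\le|X|+2\sum_v\deg(v)\tr{(\psi(v)-\theta)^+}.
\]
Choose $\theta$ by binary search among the polynomially many multiples of
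$R/m$ in the possible range of $\psi$. Restricting to them changes $C^*$ by
$O(1)$. Keep a guess $C$, initially $|X|$. If $\Sigma_1$ would exceed $3C$,
then every $\theta'\ge\theta$ has $\sum\deg(v)\tr{\psi(v)-\theta'}>C$, and we
discard these values. If $\Sigma_2$ would exceed $3C$ we discard every
$\theta'\le\theta$. When no value remains, double $C$ and start over. After
each change of $\theta$ recompute the radii from scratch. Reveal edges only
when both sums are at most $3C$.

Thus $C=O(C^*)$ throughout, $\tO(1)$ thresholds are tried, and each costs
time $\tO(C)$.
\end{proof}

\paragraph*{Analysis}
We now show that credits pay for $C^*$. Call an outer blossom {\em large} if
$|B|\ge\phi^2d/4$. A large blossom has $\epsilon(B)\ge\epsilon_0$, where
\[\epsilon_0=\min\{1,\phi^2dT/(4n)\}.\]
The giant is large. Indeed, the number of edges of $X$ is at least $\phi d$
times its maximum degree. So the giant contains at least $\phi d$ ports, and
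a vertex has at most 4 ports in $X$.

Call an edge {\em tiny} if its ends lie in a common outer blossom that is not
large. Since $G$ is simple, a port $v$ has at most $\phi\deg(v)/4$ tiny
edges. So the expansion of $X$ survives their deletion, with $\phi/2$ in
place of $\phi$.

Let $\zeta(e)$ be the sum of $z^+(B)$ over the large blossoms that $e$
leaves. An unused edge has $\xi(e)\ge\epsilon_0\zeta(e)$. Let $\rho(v)$ be
the time during which the maximal outer blossom containing $v$ is large but
is not the giant. Let $\tau_*=\min_v\tau_v$. For $e=uv$ the definitions give
\begin{equation}\label{zeta}
|\tau_u-\tau_v|\le\zeta(e)\le\rho(u)+\rho(v)+|\tau_u-\tau_v|.
\end{equation}

Let $e=uv$ be unused and not tiny, with $v$ on the head side. By
\eqref{kappa} at time $\tau$,
$\psi(v)-\psi(u)=\kappa(e)+2(\tau_v-\tau_e)$. If $\tau_v<\tau_e$ then $e$
leaves the giant between these two times. If $\tau_e<\tau_v$ then $v$ is in a
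large blossom other than the giant between them. Also
$r(e)=s(e)+p'(e)-\kappa(e)$ and $p'(e)\le p(e)$. Hence
\begin{equation}\label{psi}
\big|\psi(v)-\psi(u)+r(e)\big|\le s(e)+p(e)+2\zeta(e)+2\rho(v).
\end{equation}

Let $\psi_1,\psi_2$ be the functions $\psi$ for the two directions, and let
$\theta_1,\theta_2$ be their medians, weighting ports by degree. Define
\begin{align*}
\sigma(v)&=\tr{\psi_1(v)-\theta_1}+\tr{\psi_2(v)-\theta_2}
+\tr{\rho(v)}+\tr{\tau_v-\tau_*},\\
Y&=\#\{\text{used edges}\}
+\sum_{e\text{ unused}}\big(\tr{s(e)+p(e)}+\tr{\zeta(e)}\big)
+\sum_{e\text{ unused, not tiny}}\tr{r(e)},
\end{align*}
where all edges are taken in $X$.

\begin{lemma}\label{ExpLem}
$\sum_v\deg(v)\sigma(v)=O(Y/\phi^2)$.
\end{lemma}

\begin{proof}
First consider $\rho$. Fix $a\in(0,R)$. For each $v$ with $\rho(v)>a$, let
$S_v$ be the set of ports in the maximal outer blossom containing $v$ at time
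$\tau_v-a$. That blossom is large and is not the giant. Every $w\in S_v$ has
$\tau_w=\tau_v$, so two such sets are equal or disjoint. Each has at most
half the volume, so expansion applies to it. An edge $uv$ leaves $S_v$ for a
set of values $a$ of measure at most $\min\{R,\zeta(uv)\}$. Integrating over
$a$ gives
\[\sum_v\deg(v)\tr{\rho(v)}\le(2/\phi)\sum_e\tr{\zeta(e)}=O(Y/\phi).\]

Next let $F$ be any function on the ports, with median $\theta$. Apply
expansion to the sets $\{F>\theta+a\}$ and $\{F<\theta-a\}$, and integrate
over $a\in(0,R)$. This gives
\[
\sum_v\deg(v)\tr{F(v)-\theta}
\le(4/\phi)\sum_{uv\text{ not tiny}}\tr{F(u)-F(v)}.
\]
For $F(v)=\tau_v$ the value $\tau_*$ is a median, and we use \eqref{zeta}.
For $F=\psi_1$ and $F=\psi_2$ we use \eqref{psi} and the bound on $\rho$. A
used edge contributes at most 1 to each sum over edges.
\end{proof}

We can now specify the credits. For an unused edge $e=uv$ let
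\[\pi(e)=\min\{1,\ \tr{s(e)+p(e)}+\sigma(u)+\sigma(v)\}.\]
Omit the $\sigma$ terms if $e$ is leftover or has level 0. Give $e$ a credit
with probability $\min\{\pi(e),\tr{\up(e)}\}$. This is done by sampling
candidates at each port, and from buckets of edges with similar values
$\tr{s+p}$, and then thinning. The value $\up(e)$ of a candidate comes from
nearest common ancestor queries. The expected time is
$\tO(N+\sum_e\pi(e))$.

Every unused edge gets a credit with probability at least $\tr{s(e)+p(e)}$.
This equals 1 at level 0. So credits and debits pay for level 0 and for
sampling from the buckets. By Lemmas \ref{RevealLem} and \ref{ExpLem}, all
other work on a piece $X$ takes time $\tO(|X|+Y)$.

By \eqref{zeta} an unused edge of $X$ has $\tr{\zeta(e)}\le\pi(e)$. By
\eqref{psi} it has $\tr{r(e)}=O(\pi(e))$ if it is not tiny. Together with
$\xi\ge\epsilon_0\zeta$, this shows the credit probabilities in $X$ sum to
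\[
\Omega(\epsilon_0)\Big(Y-\#\{\text{used edges}\}-\sum_e\tr{r(e)^-}\Big).
\]
The proof of Lemma \ref{AvgLem} shows that the expectation of $\tr{r(e)^-}$
is at most the probability that $e$ is used. So over the whole round the two
subtracted terms have expected total $O(NT)$. By \eqref{credits} the values
$Y$ have expected total $\tO((m+NT)/\epsilon_0)$.

The expected time for the round is therefore
\[
\tO\Big(T(N+nd)+\Big(1+\frac n{dT}\Big)(m+NT)\Big)
=\tO\big(m+NT+n\sqrt{m+NT}\big).
\]
This completes the proof of Lemma \ref{RoundLem}.

\section{The Weighted Matching Algorithm}\label{AlgSec}

A change of costs has {\em size} at most $\Gamma$ if each edge changes by at
most $w(e)+\mu(e)$, for some $w\ge0$ on edges and $\mu\ge0$ on vertices with
\[\sum_ew(e)+\sum_vf(v)\mu(v)\le\Gamma.\]
Here $\mu(e)$ is summed over the vertices of $e$, and the parts of a cut edge
are counted together. Sizes add. A change of size $\Gamma$ alters the cost of
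any solution by at most $\Gamma$.

\paragraph{Removing the stubs}
\begin{lemma}\label{CoreLem}
Consider a network that has a solution and is obtained from a simple graph
with half-edges by cutting edges into at most three parts. Suppose its
demands are at most $f$, and $\Phi=O(m)$. Suppose we have a state of gap at
most $\Gamma$, where $\Gamma>0$, with all stubs at joints and no joint in a
blossom. Let $\varepsilon\le1$ be $\Omega(1/\log n)$ and let
$K=(m\Phi)^{1/3}$. In expected time $\tO(m+n\sqrt m+K(n+K))$ we can change
the costs by size at most $\varepsilon\Gamma$ and find a clean state without
stubs.
\end{lemma}

\begin{proof}
Let $\Delta_1=\min\{\Phi,\lceil K^2/(n+K)\rceil\}$ and let $C$ be a large
constant. There are three stages.

\medskip\noindent{\em Stage 1: reducing to $\Delta_1$ stubs.}
Measure costs in units of $\varepsilon\Gamma/(C\Phi)$. For each blossom,
round the sum of $z$ over it and its ancestors down to an even integer.
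Adjust the costs so that each slack equals its old value rounded down to an
even integer. By (B1) each cost changes by $O(1)$. A set $x\oplus x^*$ has at
most $2\Phi$ ends inside blossoms, so the gap grows by $O(\Phi)$. Let
$c^0,x^0,y^0$ denote the resulting values.

To {\em reset} an edge, give it cost $c^0(e)+2$ if $x(e)=0$ and $c^0(e)-2$ if
$x(e)=1$. This never lowers its slack. Stubs are not reset. A phase has three
steps.
\begin{enumerate}
\item Dissolve maximal blossoms with $z=0$ until there are none. Reset all
edges not inside blossoms.
\item In the contracted graph of tight edges, find a maximal set of
edge-disjoint alternating trails that start and finish at leaves or with
half-edges. Augment them and reset their edges in the contracted graph.
\item Search for one unit of time.
\end{enumerate}
Step 2 takes linear time by Gabow's algorithm \cite{G21} for a maximal set of
edge-disjoint augmenting trails in a multigraph. (Label the two sides of each
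node matched and unmatched. Treat leaves, and a new endpoint for each
half-edge, as free vertices. Subdivide edges whose two labels differ.)

The edges reset in Step 2 are no longer tight, and every maximal blossom has
$z\ge1$. So Step 3 finds no augmenting trail at time 0. Its next event occurs
at an integer time, by the usual parity argument. Let $H(v)$ be the change in
$y(v)+z\{B:v\in B\}$ since the first phase began. An edge $uv$ has slack
congruent to $H(u)+H(v)$ modulo 2, and all remaining leaves have the same
$H$. So all nodes in the trees have the same parity, and an edge with two
outer ends has even slack. Thus Step 3 always runs for the full unit.

Suppose $\Delta$ stubs remain after $t$ phases. Let $x^*$ be optimal for
$c^0$. Equation \eqref{len} gives
\[
c^0\cdot(x-x^0)\ge y^0(\text{spent leaves}),\qquad
c\cdot(x^*-x)=\ell(x\oplus x^*)+y^0(\text{other leaves})+\Delta t.
\]
Also $c^0\cdot(x^*-x^0)$ equals $y^0(\text{all leaves})$ plus the gap after
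rounding. The set $x\oplus x^*$ has $O(\Phi+\Delta)$ edges, and
$|c-c^0|\le2$. Combining these facts,
\[\ell(x\oplus x^*)+\Delta t=O(C\Phi/\varepsilon+\Delta).\]
So $\tO(\Phi/\Delta_1)$ phases make $\Delta\le\Delta_1$, and the gap is then
$O(\Gamma)$ in the original units. Clean the state. The stage takes time
$\tO(m+K(n+K))$. Each edge has changed by $O(1)$ units, so the change has
size $O(\varepsilon\Gamma/C)$.

\medskip\noindent{\em Stage 2: rounds.}
Let $\beta=\varepsilon/(C\log^2n)$. While $\Delta\ge1/\beta$, apply Lemma
\ref{RoundLem} with
\[T=\lceil\beta\Delta\rceil,\qquad L=\varepsilon\Gamma/(C\Delta\log^3n).\]

Suppose the outcome is (b). Apply Lemma \ref{PenLem} to $\bar p$, and keep
the new state. The costs change by a total of
$O(LT\log^2n)=O(\varepsilon L\Delta/C)$. Every augmenting trail now has
length at least $L/6$. So an ordinary search on all the edges runs until time
$L/13$. Altogether the gap drops by $\Omega(L\Delta)$.

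Suppose the outcome is (a). While some maximal blossom has $\chi_B(P)>0$ for
one of the trails $P$, dissolve it. These blossoms have total $z$-value at
most $LT$. The trails now have total length $O(LT\log n)$, and they are
alternating trails of the contracted graph. Lower $\bc$ to make their edges
in the contracted graph tight. The total cost change is $O(LT\log n)$. There
are $\tO(\Phi)$ such edges, since a trail passing through a vertex uses an
edge of value 1 there.

Take two copies of this tight graph, and join the two copies of each
half-edge. The result has at least $T/2$ trails between leaves, with each
edge on $O(\log n)$ of them. Let $k$ be the greatest number of edge-disjoint
such trails. We use the minimax theorem for integer skew-symmetric flow
\cite{GK}: the maximum flow value, here $2k$, equals the minimum capacity of
an odd barrier. That capacity counts the arcs leaving the source side of the
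barrier, except for one arc into each fragment. Deleting the counted edges
leaves a barrier of capacity 0. So $2k$ edges meet all the trails, and
$k=\Omega(T/\log n)$.

Finding a balanced set with a prescribed even number of stubs is an
$f$-factor problem on a simple graph of linear size. (Merge the leaves into
one vertex, and subdivide each edge two or three times according to its
types.) The algorithm of \cite{O} finds an $f$-factor, if one exists, with
probability at least $2/3$ in almost-linear time. Here that is
$\Phi^{1+o(1)}$ up to logarithmic factors, which is $\tO(K^2)$. One of the
two copies contains $\Omega(T/\log n)$ stubs of the set found. Augment that
copy and clean the state.

Outcome (a) occurs $O(\beta^{-1}\log^2n)$ times. Its cost changes total
$O(\varepsilon\Gamma/C)$, and they increase the gap by no more than that.
Hence the values $L\Delta$ sum to $O(\Gamma)$ over the rounds with outcome
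(b). There are $\tO(1)$ such rounds, and their cost changes also total
$O(\varepsilon\Gamma/C)$. This proves $(*)$. Since $NT=O(K^2)$, the time is
as claimed.

A round can fail by running too long, by a search that stops before time
$L/13$, or by not finding the $f$-factor. Each failure is detected. We then
restore the state and repeat the round. Each attempt succeeds with constant
probability.

\medskip\noindent{\em Stage 3.}
Remove the last $\tO(1)$ stubs by ordinary searches, and clean the state.
Each search finds a trail, since the gap cannot become negative.
\end{proof}

\noindent{\bf Remark:} When $\Phi=O(n)$ the algorithm of \cite{O} is not
needed. The bound \eqref{old} solves these $f$-factor problems in time
$\tO(n^{3/2})$ altogether.

\paragraph{Scaling}
Let $c$ denote the true costs of the network for $G$.

\begin{lemma}\label{ScaleLem}
Suppose we have a clean state without stubs, for costs $c'$ that differ from
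$c$ by size at most $\Gamma$. Then we can find one for costs that differ from
$c$ by size at most $\Gamma/2$, in expected time $\tO(K(n+K))$.
\end{lemma}

\begin{proof}
Call the given state {\em old}, and let $w,\mu$ witness the size. Add
$\Gamma/\Phi$ to each $\mu(v)$. Lower each $y(v)$ by $\mu(v)$ and each
$c'(e)$ by $\mu(e)$. This preserves all slacks and gives
\begin{equation}\label{onesided}
-w(e)\le c(e)-c'(e)\le w(e)+2\mu(e).
\end{equation}
For an old blossom $S$, let $\Gamma(S)$ be $\sum_{v\in S}f(v)\mu(v)$ plus the
sum of $w$ over the edges with two ends in $S$. Define $\Gamma(V)$ using all
vertices and edges. Then $0<\Gamma(S)\le\Gamma(V)\le2\Gamma$.

For $S$ an old blossom or a single vertex, define a network $\mathcal N(S)$
on the vertices of $S$. It contains the edges inside $S$, with costs $c$.
Every other end at a vertex of $S$ becomes a half-edge. Its cost is chosen to
make it tight under the old duals of the vertices and blossoms contained in
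$S$, including $S$ itself. Let $\mathcal N(V)$ be the whole network.

Partition the forest of old blossoms into heavy paths. Working bottom-up, we
find an optimal state of $\mathcal N(S)$ for the top $S$ of each path, and
finally for $S=V$, whose path is taken to be empty. We maintain that the
cost changes made for $S$ and its descendants have size at most
$\Gamma(S)/4$.

The {\em children} of $S$ are the maximal old blossoms in $S$ that are not on
its path, and the vertices of $S$ in none of these. Optimal states for the
children are available. (For a vertex use the old values.) If the path is
nonempty, choose a vertex $v_0$ in its last blossom and lower the demand of
$v_0$ by 1. This vertex is a child. All half-edges of $\mathcal N(v_0)$ are
tight, so flipping one of them restores its optimality.

Glue the children together as follows. An edge of $\mathcal N(S)$ that is not
inside a child is cut into the one or two half-edges that represent it in the
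children, and a {\em middle} part. The middle part gets the rest of the cost,
computed before any changes made in the children. Give it the value that
minimizes its cost. Put a stub at each joint whose demand is unmet. Joints
and leaves get $y=0$, and stubs get cost 0. This is a state.

We claim its gap is at most $3\Gamma(S)$. Let $P$ be the trail of (B2) in the
old state from $\eta(S)$ to $v_0$, ending with type $-1$. For the empty path
let $P=\emptyset$. Flipping $P$ in the old vector gives a solution $x^1$ of
the glued network.

First use the old costs $c'$. Then $x^1$ is optimal in each child. For a
blossom this holds because the part of $P$ in that child has length 0. For a
vertex all solutions have equal cost. We check that $x^1$ is also optimal on
each middle part. Flipping the middle part of $e$ from its old value costs
\[s(e)+\sum_{B\text{ on the path}}\chi_B(e)z(B),\]
where $s(e)$ is taken as 0 if $e$ leaves the blossom $S$. The edges of $P$
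have $s(e)=0$. Also $P$ contains the base edge of every blossom on the path,
and none of their petals. So this cost is nonpositive on $P$ and nonnegative
elsewhere, as required.

Now replace $c'$ by $c$. By \eqref{onesided}, the cost of $x^1$ exceeds the
sum of the optima of the children and middle parts by at most $2\Gamma(S)$.
The changes made in the children add at most $\Gamma(S)/2$. The glued vector
attains all these optima, and its leaves have $y=0$. The claim follows.

Apply Lemma \ref{CoreLem} with gap bound $3\Gamma(S)$ and
$\varepsilon=1/(12(\log_2n+2))$. Then restore the demand of $v_0$, adding a
stub there and choosing the dual of its leaf to make it tight. Remove that
stub by one ordinary search, and clean. This gives the optimal state of
$\mathcal N(S)$.

The sets $S$ fall into at most $\log_2n+2$ families of disjoint sets. So the
cost changes have the size we claimed, and their total is at most
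$\Gamma(V)/4\le\Gamma/2$.

Within one family the parameters of the subproblems sum to $O(n)$, $O(m)$ and
$O(\Phi)$. So the times of Lemma \ref{CoreLem} sum to
$\tO(m+n\sqrt m+K(n+K))$, using H\"older's inequality for the term $K^2$. For
the given graph $\sqrt m\le n\le\Phi$, so $m\le n\sqrt m\le nK$.
\end{proof}

\paragraph{Time bound}
Start with $c'=0$, the empty $f$-matching, and all duals 0. The difference
from $c$ has size at most $mW$. After $O(\log(nW))$ applications of Lemma
\ref{ScaleLem} the size is below $1/2$. The true costs are integers, so the
solution is then optimal for them.

All numbers can be kept to $\tO(1)$ bits. Round the unit of Stage 1 and $L$
to powers of two, penalties up to nearby dyadic values, and delays down to
multiples of $R_j/2^{\Theta(\log n)}$. This affects only constants. Apart
from the integral phases of Stage 1, any one value is affected by just
$\tO(1)$ searches whose duals are kept, and each adds $O(\log n)$ bits.

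\begin{theorem}\label{MainThm}
A maximum weight $f$-matching of a simple graph with integer weights can be
found by a Las Vegas algorithm in expected time
\[\tO\big(n\,(m f(V))^{1/3}+(m f(V))^{2/3}\big).\]
For $f(V)=O(n)$, and in particular for ordinary matching, the time is
$\tO(n^{4/3}m^{1/3})$. \hfill$\Box$
\end{theorem}

Adding $2mW+1$ to every weight gives the same bounds for a maximum weight
$f$-factor or perfect matching.

\end{document}
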